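\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\FF}{\mathbf F}
\newcommand{\EE}{\mathbb E}
\newcommand{\bn}{\mathcal W^{k-1}_{n,d}}

\begin{document}

\title{Emptiness of Brill-Noether loci in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a very general complex curve of genus $g$. We prove that every semistable bundle $E$ on $X$, of any rank $n$, satisfies $h^0(E)h^1(E)\le C^2n^2g^{2-2\beta}$, where $C$ and $\beta>0$ are absolute constants. Thus all non-empty Brill-Noether loci lie under a hyperbola with the same asymptotes as the Brill-Noether curve, and $h^0(E)/n$ exceeds the Riemann-Roch bound by at most $Cg^{1-\beta}$. The bounds in the literature which hold in all ranks allow an excess of order $g$, and such an excess does occur on some Petri curves. The proof is an induction on the genus, using a degeneration one of whose components is an expander covering of a fixed curve.
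\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a non-singular projective curve of genus $g\ge2$ over $\mathbb C$. The {\it Brill-Noether locus} $\bn$ parametrises the stable bundles on $X$ of rank $n$ and degree $d$ which have at least $k$ independent sections. The first problem of Brill-Noether theory is to decide for which $(n,d,k)$ this locus is non-empty.

For $n=1$ and $X$ general, the Brill-Noether theorem answers this. Its emptiness half, due to Griffiths and Harris \cite{GH}, says that $h^0(L)h^1(L)\le g$ for all line bundles $L$. In degree $g-1$ it lowers Clifford's bound for $h^0$ from about $g/2$ to $\sqrt g$. In higher rank there are good substitutes for the existence half \cite{Te1,BMNO}, but the emptiness half has had no counterpart. At slope $g-1$, the best published bound for $h^0/n$ valid in all ranks is about $g/4$ \cite{FL}, while the constructions of \cite{Te1,BMNO} give about $\sqrt g$.

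The purpose of this paper is to show that the truth is smaller than Clifford's bound by a power of the genus, uniformly in the rank. We prove (see Theorem \ref{main} and Corollary \ref{corB}) that there are absolute constants $C$ and $\beta>0$ with the following properties:

{\it if $X$ is very general and $E$ is semistable of rank $n$, then}
\begin{equation}
h^0(E)\,h^1(E)\le C^2\,n^2\,g^{2-2\beta}.\tag{A}
\end{equation}
Moreover,

{\it if $X$ is very general and $E$ is any vector bundle of rank $n$, then}
\begin{equation}
0\le h^0(E)-\max_{E'\subset E}\chi(E')\le C\,n\,g^{1-\beta},\tag{B}
\end{equation}
{\it the maximum being taken over all subbundles, including $0$.}

These statements are best viewed on the {\it Brill-Noether map} (BN map) of \cite{BGN,BMNO}, where a non-empty locus is marked by the point $(\mu,\lambda)=(d/n,k/n)$. Mercat has asked for a function, as small as possible, whose graph lies above all such points (see \cite[Section 3]{Ne}). By (A) they all satisfy
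$$\lambda(\lambda-\mu+g-1)\le C^2g^{2-2\beta}.$$
It follows that, as $g$ grows, they occupy a vanishing proportion of the region left open by the theorems of Clifford and Riemann-Roch. Line bundles show that $\beta$ cannot exceed $1/2$. Our value of $\beta$ is very small, and we do not determine the best one.

We prove (A) by degenerating $X$ to a union of $N$ general curves $Y_v$ of genus about $g/N$ and one further curve $Z$ which joins them. Here $N$ is an absolute constant. One expects $X$ to have at most as many sections as all the $Y_v$ together, and our task is to improve this by a fixed factor $1-\epsilon_0$. If there were no improvement, the limit sections on $Z$ with poles of bounded order would behave like the sections of a subbundle of at most half the rank. We take for $Z$ an expander covering, and this forces them to lie, for the most part, in a true subbundle. On the other hand, we can choose the limit of $E$ so that no such subbundle exists.

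Section 2 reviews earlier results and fixes notation. Section 3 studies subbundles of direct images under expander coverings, and section 4 constructs the limit of $E$. Assertions (A) and (B) are proved in section 5. In section 6 we compare the resulting region of the BN map with those known before.

\section{A survey of the known bounds}

The expected dimension of $\bn$ is $n^2(g-1)+1-k(k-d+n(g-1))$. It equals $1$ along the {\it Brill-Noether curve} (BN curve)
$$\lambda(\lambda-\mu+g-1)=g-1.$$
Teixidor \cite{Te1} and Brambila-Paz, Mercat, Newstead and Ongay \cite{BMNO} constructed stable bundles in polygonal regions whose upper boundaries stay within vertical distance $1$ of this curve. The curve is not an upper bound, however. Non-empty loci of negative expected dimension occur on general curves; see \cite{Ne} and, for recent constructions, \cite{BN}.

The basic upper bound is Clifford's theorem, $\lambda\le\mu/2+1$ for $0\le\mu\le2g-2$ \cite[Theorem 2.1]{BGN}. It was refined by Re \cite{Re} and Mercat \cite{M2}. The exact boundary is known for $0<\mu<2$ \cite{BGN,M1}, and for hyperelliptic curves \cite{BMNO}. On a general curve, Teixidor \cite{Te2} obtained the expected bound for bundles of rank $2$ with canonical determinant. The strongest published bound which applies to a general curve of large genus in every rank is that of Feyzbakhsh and Li \cite[Theorem 1.1]{FL}:
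\begin{equation}\label{FL}
\lambda<1+\frac{g}{4(g-1)^2}\,\mu^2+\frac1g\qquad(0\le\mu\le g-1).
\end{equation}
They proved it for curves which generate the Picard group of a K3 surface. Bounds which are uniform in the rank are also what is needed in the study of stability conditions \cite{FKLR,FN}.

\medskip

We now fix our conventions. The curves carrying a semistable bundle of rank $n$ and degree $d$ with $h^0\ge k$ form a closed subset of $\mathcal M_g$, because relative moduli spaces of semistable sheaves are projective \cite[Theorem 1.21]{Si}. A curve is {\it very general} if it lies in none of these subsets, apart from those equal to $\mathcal M_g$. So if such a bundle exists on a very general curve, one exists on every curve of genus $g$ over every algebraically closed extension of $\mathbb C$.

For real $g\ge2$, let $\sigma(g)$ be the least $\sigma\ge0$ such that
$$h^0(E)h^1(E)\le\sigma^2(\rk E)^2$$
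for all semistable $E$ on very general curves of genus between $2$ and $g$. It is finite by Clifford's theorem. Put $\sigma(g)=0$ for $g<2$.

The {\it reduced slopes} of a bundle are the numbers $\chi/\rk$ of its Harder-Narasimhan factors. We identify a subbundle with its generic fibre, and write $x_+=\max(x,0)$.

A {\it degree function} on a finite-dimensional vector space is a function $\delta$ on its subspaces, bounded above and with values in a discrete subgroup of $\mathbb R$, such that $\delta(0)=0$ and
$$\delta(A+A')+\delta(A\cap A')\ge\delta(A)+\delta(A').$$
It induces degree functions on subquotients. By the usual argument it has a Harder-Narasimhan filtration, which can be refined so that the factors are stable. If the factors have dimensions $n_i$ and slopes $\mu_i$, then
\begin{equation}\label{HN}
\max_A\,(\delta(A)-c\dim A)=\sum n_i(\mu_i-c)_+ .
\end{equation}
The largest $A$ attaining the maximum is the step formed by the factors of slope $\ge c$.

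\section{Subbundles of direct images}

In this section we construct the curve $Z$ and prove the property of it that we need, Proposition \ref{gap}. Fix once and for all a curve $B_0$ of genus $2$, a closed coordinate disc of radius $1$ centred at a point $z_0\in B_0$, and a surjection $\pi_1(B_0,z_0)\to SL_2(\mathbb Z)$. A connected \'etale covering of $B_0$ of degree $m$ has genus $m+1$.

We begin with a mean value estimate, of the kind used for limit multiplicities in \cite{DW}.

\begin{lemma}\label{base}
For every $\kappa>0$ there is a connected Galois \'etale covering $B\to B_0$, of degree $m\ge\kappa^{-2}$, such that every bundle $G$ on $B$ has a subbundle $G'$ with
$$h^0(G)\le\chi(G')+\kappa m\rk G.$$
\end{lemma}

\begin{proof}
Take for $G'$ the part of the Harder-Narasimhan filtration with positive reduced slopes. By Serre duality it suffices to prove $h^0(G)\le\kappa m\rk G$ for $G$ stable of slope $\tau m$ with $\tau\le1$.

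Choose $r<1$ with $-\log(1-r^2)\ge1/\kappa$. Since $\pi_1(B_0)$ is residually finite, we can choose $B$ with $m\ge\kappa^{-2}$ so that every uniformisation of $B$ by the unit disc is injective on $\{|\zeta|<r\}$. Give $B$ its hyperbolic metric, of area $4\pi m$, and give $G$ a metric of constant central curvature \cite{NS}. On the disc, $G$ becomes a trivial bundle with the standard metric multiplied by $(1-|\zeta|^2)^\tau$. For $s\in H^0(G)$, the mean value inequality gives
$$\|s\|^2_{L^2}\ge|s(0)|^2\int_{|\zeta|<r}4(1-|\zeta|^2)^{\tau-2}\ge\frac{4\pi}{\kappa}|s(0)|^2 .$$
Evaluation at a point has rank at most $\rk G$. Hence an orthonormal basis of $H^0(G)$ satisfies $\sum|s_i|^2\le\kappa\rk G/4\pi$ everywhere. Now integrate over $B$.
\end{proof}

Let $B\to B_0$ be any connected Galois \'etale covering, of degree $m$, and let $P\subset B$ be the fibre over $z_0$. Let $p>m$ be an odd prime, and put
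$$M=(p+1)/2,\qquad N=2m.$$
The action of $\pi_1(B_0)$ on $\mathbb P^1(\mathbb F_p)$ defines an \'etale covering of $B_0$ of degree $2M$. Let $f:Z\to B$ be its pull-back. The image of $\pi_1(B)$ in $SL_2(\mathbb F_p)$ is normal of index less than $p$. It therefore contains all elements of order $p$, and is the whole group. So $Z$ is connected, and
$$g(Z)-1=NM.$$

Colour half of the points of $\mathbb P^1(\mathbb F_p)$ black and the others white. This divides each fibre $f^{-1}(z)$, $z\in P$, into two divisors of degree $M$. Call the resulting divisors $D_1,\dots,D_N$, and their sum $D=f^*P$.

Let $F$ be a bundle on $Z$ and $W=f_*F$. For $z\in P$ the fibre $W_z$ is the sum of a black and a white part. A subspace $S\subset W_z$ is {\it split} if it is the sum of its intersections with the two parts. The {\it defect} $\dfc S$ is the codimension in $S$ of its largest split subspace. Passing to a hyperplane changes the defect by at most $1$, so
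\begin{equation}\label{lip}
\dfc S\le\dfc S'+\dist(S,S'),\qquad\dist(S,S'):=\dim\,(S+S')/(S\cap S').
\end{equation}

Let $T\subset W$ be a subbundle. Then $A\mapsto\rk(T\cap f_*A)/2M$ is a degree function on the generic fibre of $F$, with slopes in $[0,1]$. For $0<\theta\le1$, let $A_\theta=A_\theta(T)\subset F$ be the step of its filtration formed by the factors of slope $\ge\theta$, and put $T_\theta=T\cap f_*A_\theta$. Then
\begin{equation}\label{ranks}
\rk T=2M\int_0^1\rk A_\theta\,d\theta,\qquad \rk T_\theta=2M\int_0^1\rk A_{\max(\theta,\theta')}\,d\theta'.
\end{equation}
We define the {\it height} of $T$ by
$$\hgt T=\int_0^1\chi(A_\theta)\,d\theta-\chi(T).$$
A subbundle of the form $f_*A$ has height $0$ and split fibres. Our aim is a quantitative converse.

\begin{lemma}\label{mono}
If $T\subset T^*$, then $A_\theta(T)\subset A_\theta(T^*)$.
\end{lemma}

\begin{proof}
Call these subbundles $A$ and $A^*$. At the generic point, $(T\cap f_*A)/(T\cap f_*(A\cap A^*))$ injects into $(T^*\cap f_*(A+A^*))/(T^*\cap f_*A^*)$. The first has rank at least $2M\theta\rk(A/A\cap A^*)$. So $A+A^*$ attains the maximum in \eqref{HN} for $T^*$ and $c=\theta$, and must equal $A^*$.
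\end{proof}

The next lemma is a version for Grassmannians of an inequality of Alexander, Taylor and Ullman \cite{ATU}. From now on, norms of operators are Hilbert-Schmidt norms, and $\avg$ denotes the mean over a circle.

\begin{lemma}\label{disc}
Let $T$ be a holomorphic subbundle of a trivial Hermitian bundle on the closed unit disc $\Delta$, smooth up to the boundary. Let $\Pi$ be the orthogonal projection onto $T$. Then
$$\avg_{\partial\Delta}\|\Pi-\Pi(0)\|^2\le\frac1{2\pi}\int_\Delta\|d\Pi\|^2.$$
\end{lemma}

\begin{proof}
With respect to $T_0\oplus T_0^\perp$, a holomorphic frame of $T$ has the form $(a,\zeta c)$, where $a,c$ are holomorphic matrices and $a(0)$ is invertible. Put
$$\psi_0=\log\det(a^*a+|\zeta|^2c^*c),\qquad\psi_1=\log\det(a^*a+c^*c).$$
Both functions are smooth. The Laplacian of $\psi_0$ is $\|d\Pi\|^2$, and $\psi_1$ is subharmonic. On $\partial\Delta$ their radial derivatives differ by
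$$2\tr\big((a^*a+c^*c)^{-1}c^*c\big)=2\tr\big(\Pi(1-\Pi(0))\big)=\|\Pi-\Pi(0)\|^2 .$$
Apply Green's formula to $\psi_0-\psi_1$.
\end{proof}

We now use expansion. The idea of applying a spectral gap to the projection onto a subspace comes from \cite{LZ}. For expanders and lower bounds for gonality, see \cite{EHK}.

\begin{lemma}\label{stablecase}
Suppose that the degree function defined by $T$ is stable, of slope $\theta$. Then $\hgt T\ge0$ and
$$m(1-\theta)\rk T\le C_1\Big(\hgt T+\sum_{z\in P}\dfc T_z\Big),$$
where $C_1$ is independent of $B$, $p$, $F$ and $T$.
\end{lemma}

\begin{proof}
Since $f$ is \'etale, $\hgt T=\theta\deg W-\deg T$. If $\theta$ is $0$ or $1$, then $T$ is $0$ or $W$ and the statement is trivial. Suppose $0<\theta<1$.

\smallskip

{\it Step 1: balanced metrics.} For $z\in B$, regard $T_z\subset\bigoplus_{y\in f^{-1}(z)}F_y$ as a representation of the quiver with arrows $T_z\to F_y$. It is semistable if
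$$\dim\Big(T_z\cap\bigoplus A_y\Big)\le\theta\sum\dim A_y$$
for all subspaces $A_y\subset F_y$. Let $H$ be an orthogonal sum of metrics on the $F_y$, and let $\Pi=(\Pi_{yy'})$ be the orthogonal projection onto $T_z$. Call $H$ {\it balanced} if $\Pi_{yy}=\theta\cdot\mathrm{id}$ for every $y$.

Along a geodesic $H\exp(t\xi)$ in the space of such orthogonal sums, the function
$$\mathcal K_z(H)=\log\det(H|T_z)-\theta\log\det H$$
has first derivative $\tr((\Pi-\theta)\xi)$ and second derivative $\|(1-\Pi)\xi\Pi\|^2$. So the balanced metrics are its minima, and form a geodesically convex set. A stable representation has a balanced metric \cite[Proposition 6.5]{Ki}. As its endomorphisms are scalars, the minimum is non-degenerate modulo scaling. By the implicit function theorem, it can be chosen smoothly in families, locally on the base.

Consider the representation at the geometric generic point of $B$. Its Harder-Narasimhan filtration is Galois invariant, and Galois invariant families $(A_y)$ are subbundles of $F$. By our hypothesis the representation is therefore semistable. The same argument, applied to the sum of its stable subrepresentations of slope $\theta$, shows that it is polystable. Stability is an open condition. So, outside a finite set $\Sigma\subset B$, the family is locally a direct sum of holomorphic families of stable representations of slope $\theta$. Hence smooth balanced metrics exist locally on $B-\Sigma$. They can be patched over any compact subset, by interpolating along geodesics with cut-off functions.

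Shrink the disc around $z_0$ to a radius in $[\frac12,1]$ such that its boundary misses the image of $\Sigma$. Let $\Delta_z$, $z\in P$, be its preimages in $B$. Surround the points of $\Sigma$ outside these by further small disjoint discs. Choose a smooth balanced metric outside the interiors of all the discs.

Over each disc, and on each sheet of $Z$, there is a holomorphic frame of $F$ which is smooth up to the boundary and orthonormal there. This is the factorisation of a loop in a general linear group into a unitary loop and a holomorphic one \cite[Theorem 8.1.1]{PS}. Extend the metric by declaring these frames orthonormal. We obtain a continuous, piecewise smooth metric $H$ on $F$, flat over the discs and balanced elsewhere.

\smallskip

{\it Step 2: the height is an energy.} The curvature $\Theta$ of $W$ is block diagonal, so $\tr((\Pi-\theta)\Theta)=0$ both inside and outside the discs. In local holomorphic frames, the logarithm of the induced metric on $\det T\otimes(\det W)^{-\theta}$ is $\mathcal K_z(H(z))$. This function is $C^1$ across the boundary circles, because there $H(z)$ is a critical point of $\mathcal K_z$. So the circles carry no curvature, and the Chern-Weil formula for a subbundle gives
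\begin{equation}\label{energy}
\hgt T=\frac1{4\pi}\int_B\|\nabla\Pi\|^2\ge0 .
\end{equation}

On $\Delta_z$, let $\Pi^\times$ consist of the blocks $\Pi_{yy'}$ with $y,y'$ of different colours. At the centre, $\Pi$ is the sum of the projection onto a split subspace and a projection of rank $\dfc T_z$. Thus $\|\Pi^\times(z)\|^2\le\dfc T_z$. Lemma \ref{disc} and \eqref{energy} give
\begin{equation}\label{cross}
\sum_{z\in P}\avg_{\partial\Delta_z}\|\Pi^\times\|^2\le4\hgt T+2\sum_{z\in P}\dfc T_z .
\end{equation}

{\it Step 3: expansion.} Let $w$ be a point of the universal covering of $B_0$. For each of the $m$ points $z\in B$ over the image of $w$, the fibre $f^{-1}(z)$ is identified with $\mathbb P^1(\mathbb F_p)$. For $y\ne y'$ in $\mathbb P^1(\mathbb F_p)$, put
$$\Psi_{yy'}(w)=\Big(\sum_z\|\Pi_{yy'}(z)\|^2\Big)^{1/2}.$$
Then $\Psi$ is a locally Lipschitz, $\pi_1(B_0)$-equivariant map to the space of functions on pairs of distinct points, with its $\ell^2$ norm. The connection is unitary and respects the blocks. So Kato's inequality $|d|s||\le|\nabla s|$ and \eqref{energy} show that the integral of $\|d\Psi\|^2$ over a fundamental domain is at most $4\pi\hgt T$.

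Fix generators of $\pi_1(B_0)$, and a hyperbolic disc $\Omega$ containing the base lift of our coordinate disc and its translates by the generators. Let $S$ be the lift of the circle chosen in Step 1, and let $\overline\Psi$ be the mean of $\Psi$ over $\Omega$. Apply the Poincar\'e and trace inequalities on $\Omega$ to each coordinate of $\Psi$. With absolute implied constants, they give
$$\avg_{\gamma S}\|\Psi-\overline\Psi\|^2=O(\hgt T)$$
when $\gamma$ is $1$ or a generator. By equivariance, $\|\gamma\overline\Psi-\overline\Psi\|^2=O(\hgt T)$.

By Selberg's theorem \cite[\S4.4]{Lu}, a vector $\psi$ in a unitary representation of $SL_2(\mathbb F_p)$ lies within $O(\max_\gamma\|\gamma\psi-\psi\|)$ of an invariant vector, uniformly in $p$. The group is transitive on pairs of distinct points. Hence there is a vector $\psi$, with all its coordinates equal, such that
$$\avg_S\|\Psi-\psi\|^2=O(\hgt T).$$
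More than half of the pairs have different colours, so $\|\psi\|^2\le2\|\psi^\times\|^2$. Together with \eqref{cross}, this yields
$$\avg_S\|\Psi\|^2=O\Big(\hgt T+\sum\dfc T_z\Big).$$
Finally, the metric is balanced over $S$. So on $S$ we have $\|\Psi\|^2=m(\rk T-\theta^2\rk W)=m(1-\theta)\rk T$.
\end{proof}

\begin{propn}\label{gap}
For every subbundle $T\subset f_*F$ we have $\hgt T\ge0$, and
\begin{gather}
\chi(T_\theta)\ge\int_0^1\chi(A_{\max(\theta,\theta')})\,d\theta'-\hgt T,\label{gap1}\\
m\int_0^1(\rk T-\rk T_\theta)\,d\theta\le2C_1\Big(\hgt T+\sum_{z\in P}\dfc T_z\Big).\label{gap2}
\end{gather}
\end{propn}

\begin{proof}
Refine the filtration of $F$ so that its factors $F_i$ are stable for our degree function, with slopes $\theta_i$. Let $T^i\subset f_*F_i$ be the induced factors of $T$. Let $\overline{T^i}$ be their saturations, and $l_i$ the length of $\overline{T^i}/T^i$. Lemma \ref{stablecase} applies to $\overline{T^i}$, so
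$$\theta_i\chi(F_i)-\chi(T^i)=\hgt\overline{T^i}+l_i\ge0 .$$
The sum of these numbers is $\hgt T$. Summing only over $\theta_i\ge\theta$ gives \eqref{gap1}.

For $z\in P$, the associated graded space $\operatorname{gr}T_z\subset\bigoplus(f_*F_i)_z$ has defect at most $\dfc T_z$, since the graded space of a split space is split. It has the same dimension as $\bigoplus(\overline{T^i})_z$, and both contain the image of $\bigoplus(T^i)_z$. By \eqref{lip},
$$\sum_{i,z}\dfc(\overline{T^i})_z\le\sum_z\dfc T_z+2\sum_i l_i .$$
The left side of \eqref{gap2} equals $m\sum(1-\theta_i)\rk T^i$. So \eqref{gap2} follows by summing the inequalities of Lemma \ref{stablecase}.
\end{proof}

\section{Limits of stable bundles}

In this section we let a stable bundle degenerate, and choose its limit on $Z$. Keep $Z$ and the $D_v$ as above. Let $Y_1,\dots,Y_N$ be non-singular curves of genus at least $2$. Glue $M$ distinct points of $Y_v$ to the points of $D_v$. The result is a stable curve of genus $g$, where
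\begin{equation}\label{genus}
g-1=2NM+\sum_v(g(Y_v)-1).
\end{equation}
Take an algebraic one-parameter smoothing with regular total space, and complete its base to $\mathbb C[[t]]$. Let $E$ be a stable bundle on the geometric generic fibre, and write
$$\rk E=n,\qquad h^0(E)=k,\qquad\chi(E)=-Nxn.$$

After a base change $t=s^e$ we get a normal surface $\mathcal X$ over $\mathbb C[[s]]$, on which $eY_v$ is a Cartier divisor cutting out $D_v$ on $Z$. For a suitable $e$, and then for all its multiples, $E$ extends to a flat sheaf $\cE$ on $\mathcal X$ whose special fibre is pure and semistable for the canonical polarisation. This is semistable reduction for the moduli space of \cite[Theorem 1.21]{Si}. Let $\Lambda_0$ and $\Lambda_v$ be the stalks of $\cE$ at the generic points of $Z$ and $Y_v$.

By a {\it lattice} we mean a finitely generated $\cO_{\mathcal X,Z}$-module $\Lambda$ which spans the space of rational sections of $E$. For $a\in\mathbb R^N$, let $\cE(\Lambda,a)$ be the coherent sheaf of rational sections which are regular on the generic fibre, lie in $\Lambda$ along $Z$, and lie in $s^{-\lfloor ea_v\rfloor}\Lambda_v$ along $Y_v$. A real number in place of $a$ stands for a constant vector. Since $\cE$ has depth $2$, it equals $\cE(\Lambda_0,0)$. Multiplication by $s$ gives
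\begin{equation}\label{shift}
\cE(s^{-1}\Lambda,a)\cong\cE(\Lambda,a-1/e).
\end{equation}

Given $\Lambda$, define
$$F^a=\cE(\Lambda,a)/\cE(s\Lambda,a),\qquad G^a=\cE(\Lambda,a+1/e)/\cE(\Lambda,a)=\bigoplus_vG_v^{a_v}.$$
Here $F^a$ is a bundle of rank $n$ on $Z$, with generic fibre $\FF=\Lambda/s\Lambda$. It increases with $a$. Changing $a_v$ changes it only along $D_v$, and adding $1$ to $a_v$ twists it by $D_v$. Similarly $G_v^a$ is a bundle of rank $n$ on $Y_v$. It increases with $\Lambda$. Multiplication by $s$ embeds $G_v^{a+1/e}$ in $G_v^a$, and $G_v^{a+1}=G_v^a(-D_v)$.

Let $V^a\subset H^0(F^a)$ be the image of $H^0(\cE(\Lambda,a))$, and let $V=\bigcup_aV^a\subset\FF$. For $a\in\mathbb R$, let $V_v(a)$ be the space of elements of $V$ which lie in $F^a$ near $D_v$. Let $c_v(a)$ be its codimension in $V$.

\begin{lemma}\label{count}
We have $\chi(F^a)+\chi(G^a)=\chi(E)$ and
$$\dim V=k,\qquad\dim V^a\ge k-h^0(G^a),\qquad c_v(a)\le h^0(G_v^a).$$
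\end{lemma}

\begin{proof}
By \eqref{shift}, the special fibre of the flat sheaf $\cE(\Lambda,a+1/e)$ is an extension of $G^a$ by $F^a$. This gives the first equality. The modules $H_a=H^0(\cE(\Lambda,a))$ are free of rank $k$, and $V^a=H_a/sH_{a+1/e}$. Hence $k-\dim V^a$ is the length of $H_{a+1/e}/H_a\subset H^0(G^a)$. The remaining statements follow, because $h^0(G_v^a)=0$ for large $a$.
\end{proof}

For a subspace $A\subset\FF$ over $\mathbb C(Z)$, put
$$\overline\chi(A)=\int_0^1\chi(A\cap F^a)\,da,\qquad\nu(A)=\int_2^3\dim_{\mathbb C}(A\cap V^a)\,da.$$
We now choose $\Lambda$ by a variant of Langton's method \cite{La}. Conditions (ii) and (iii) below are an averaged form of $\alpha$-semistability for coherent systems \cite{LP}.

\begin{lemma}\label{lattice}
Let $\alpha\in(0,1)$ be rational. After multiplying the $\Lambda_v$ by suitable powers of $s$, one can choose $\Lambda$ so that
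\begin{enumerate}
\item[(i)] for $|a|\le3$, the reduced slopes of $G_v^a$ lie within $14M$ of $-x$;
\item[(ii)] $\overline\chi(A)+\alpha\nu(A)\le0$ for all $A\subset\FF$;
\item[(iii)] $\overline\chi(\FF)+\alpha\nu(\FF)\ge-(NMn+k)/e$.
\end{enumerate}
\end{lemma}

\begin{proof}
First take $\Lambda=\Lambda_0$. Then $G_v^0$ is a subsheaf of the semistable sheaf $\cE/s\cE$, and $G_v^{-1/e}$ is a quotient of it. Since $G_v^{-1/e}(-D_v)\subset G_v^0$, the reduced slopes of $G_v^0$ lie in an interval of length $M$. Likewise $F^{-1/e}$ is a subsheaf and $F^0$ is a quotient, so the reduced slopes of $F^0$ lie in an interval of length $NM$.

Multiplying $\Lambda_v$ by a power of $s^e$ twists these bundles by line bundles. So we can arrange that the reduced slopes of every $G_v^0$ lie within $M$ of $-x$. By Lemma \ref{count}, those of $F^0$ then lie in $[-2NM,2NM]$. Write $F_0^a$ for the bundles $F^a$ of the lattice $\Lambda_0$. Since $g(Z)-1=NM$, all non-zero subsheaves of $F_0^a$ have negative degree when $a\le-4$. All quotients of $F_0^a$ have $\chi\ge0$ when $a\ge2$.

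Put $\Lambda_-=s^{10e}\Lambda_0$ and $\Lambda_+=s^{-10e}\Lambda_0$. By \eqref{shift}, every lattice between these two satisfies (i). For any lattice $\Lambda$, put
$$\cN(\Lambda)=\frac1e\sum_{j=1}^e\Big(\chi\big[\cE(\Lambda,j/e)\big]+\alpha\operatorname{length}\big[H^0(\cE(\Lambda,2+j/e))\big]\Big).$$
The brackets mean that we measure relative to the same object for $\Lambda_0$. For example, $\chi[\mathcal F]=\chi(\mathcal F/\mathcal F\cap\mathcal F_0)-\chi(\mathcal F_0/\mathcal F\cap\mathcal F_0)$.

The sheaf $\cE(\Lambda\cap\Lambda',a)$ is the intersection of $\cE(\Lambda,a)$ and $\cE(\Lambda',a)$, while $\cE(\Lambda+\Lambda',a)$ contains their sum with finite colength. Hence
\begin{equation}\label{super}
\cN(\Lambda+\Lambda')+\cN(\Lambda\cap\Lambda')\ge\cN(\Lambda)+\cN(\Lambda').
\end{equation}

Suppose $\Lambda\supset\Lambda_+$, and filter it by the lattices $\Lambda\cap s^{-i}\Lambda_0$, $i\ge10e$. For $0\le a\le3$, the successive quotients of the corresponding sheaves embed in bundles $F_0^{a'}$ with $a'\le-7$. They have $\chi\le0$ and no sections, so $\cN(\Lambda)\le\cN(\Lambda_+)$.

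Suppose $\Lambda\subset\Lambda_-$, and use the lattices $\Lambda+s^i\Lambda_0$, $i\ge10e$. Each successive quotient receives a generically surjective map from some $F_0^{a'}$ with $a'\ge10$, and so has $\chi\ge0$. The length term increases with the lattice. Thus $\cN(\Lambda)\le\cN(\Lambda_-)$.

By \eqref{super}, replacing an arbitrary $\Lambda$ by $(\Lambda\cap\Lambda_+)+\Lambda_-$ therefore does not decrease $\cN$. Between $\Lambda_-$ and $\Lambda_+$ the function $\cN$ is bounded above, since $\chi$ of a subsheaf of $\cE(\Lambda_+,a)/\cE(\Lambda_-,a)$ is at most $h^0$ of this fixed sheaf. The values of $\cN$ are discrete. So $\cN$ attains its maximum over all lattices at some $\Lambda$ between $\Lambda_-$ and $\Lambda_+$.

Given $A\subset\FF$, let $\Lambda'\supset\Lambda$ be the lattice with $s\Lambda'/s\Lambda=A$. Multiplication by $s$ identifies $\cE(\Lambda',a)/\cE(\Lambda,a)$ with $A\cap F^{a-1/e}$. It identifies the quotient of their modules of sections with $A\cap V^{a-1/e}$. Therefore
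$$\overline\chi(A)+\alpha\nu(A)=\cN(\Lambda')-\cN(\Lambda)\le0,$$
which is (ii). In the same way,
$$0\le\cN(\Lambda)-\cN(s\Lambda)=\overline\chi(\FF)+\alpha\nu(\FF)+\frac1e\big(\chi(F^1)-\chi(F^0)+\alpha\dim V^3/V^2\big),$$
which gives (iii).
\end{proof}

Condition (ii) concerns an average of bundles. We show next that a single random bundle nearly satisfies it. Let $b$ be uniformly distributed in $[\frac12,\frac32)^N$. The function $\chi(A\cap F^a)-M\dim A\sum a_v$ is a sum of functions of the separate $a_v$, each of period $1$. Hence
\begin{equation}\label{mean}
\EE\,\chi(A\cap F^b)=\overline\chi(A)+\tfrac12NM\dim A.
\end{equation}
Consider the degree function
$$\delta^b(A)=\chi(A\cap F^b)-\tfrac12NM\dim A+\alpha\nu(A).$$

\begin{lemma}\label{random}
Let $\Lambda$ be as in Lemma \ref{lattice}. For every subspace $A^*\subset\FF$,
$$\EE\max_{A\subset A^*}\delta^b(A)\le M\sqrt N\dim A^*.$$
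\end{lemma}

\begin{proof}
For a degree function $\delta$, put $Q(\delta)=\sum n_i(\mu_i)_+^2$. By \eqref{HN},
$$Q(\delta)=2\int_0^\infty\max_A\,(\delta(A)-c\dim A)\,dc.$$
For any filtration of the space, $\delta(A)$ is at most the sum of the induced degrees of the graded pieces of $A$. So $Q(\delta)$ is at most the sum of the values of $Q$ on the factors.

Let $\delta_v$ be the conditional expectation of $\delta^b$ given $b_1,\dots,b_v$. It is a degree function on $A^*$. By \eqref{mean} and (ii), $Q(\delta_0)=0$. On a subquotient of dimension $r$, the total degrees for $\delta_v$ and $\delta_{v-1}$ differ by at most $Mr$, because adding $1$ to $b_v$ twists by $D_v$.

Consider a Harder-Narasimhan factor of $\delta_{v-1}$, of slope $\mu$. Its slopes for $\delta_v$ have the form $\mu+\xi_j$ with $|\xi_j|\le M$. The sum of the $\xi_j$, weighted by dimension, has conditional expectation $0$. Since $(\mu+\xi)_+^2\le\mu_+^2+2\mu_+\xi+\xi^2$, we get
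$$\EE\,Q(\delta_v)\le\EE\,Q(\delta_{v-1})+M^2\dim A^*.$$
Thus $\EE\,Q(\delta_N)\le NM^2\dim A^*$. Finally $\max\delta_N=\sum n_i(\mu_i)_+\le(Q(\delta_N)\dim A^*)^{1/2}$.
\end{proof}

\section{Emptiness of Brill-Noether loci}

We can now prove assertions (A) and (B). The inductive step is as follows.

\begin{propn}\label{step}
There are absolute constants $N\ge2$, $\sigma_0>0$ and $0<\epsilon_0<\frac12$ such that, for all $g$,
$$\sigma(g)\le(1-\epsilon_0)\,N\max\{\sigma_0,\sigma(g/N)\}.$$
\end{propn}

\begin{proof}
Let $\alpha\in(0,\frac1{10})$ be rational. It will be fixed at the end, in terms of $C_1$ alone. Put
$$\epsilon=\frac{\alpha^2}{3200},\qquad\kappa=\frac{\alpha^2\epsilon}{42},\qquad\epsilon_0=\frac{\alpha^2\epsilon}{12}.$$
Take $B$ and $m$ from Lemma \ref{base}, and put $N=2m$ and $\sigma_0=N/\epsilon$. Write $\sigma=\max\{\sigma_0,\sigma(g/N)\}$.

By monotonicity, it suffices to treat curves of genus exactly $g$. Suppose then that a very general curve of genus $g$ has a semistable bundle $E$ with
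\begin{equation}\label{bad}
h^0(E)h^1(E)>(1-\epsilon_0)^2N^2\sigma^2(\rk E)^2 .
\end{equation}
By Serre duality we may assume that its reduced slope is $-Nx$ with $x\ge0$. Put
$$\phi(y)=\tfrac12\big(\sqrt{y^2+4\sigma^2}-y\big),\qquad\ell=\sqrt{x^2+4\sigma^2},\qquad\rho=\phi(x)/\ell .$$
Thus $\phi(y)$ is the larger root of $\lambda(\lambda+y)=\sigma^2$. So \eqref{bad} implies
\begin{equation}\label{many}
h^0(E)\ge(1-2\epsilon_0)N\phi(x)\rk E.
\end{equation}
We have $\phi'(x)=-\rho$, $0<\rho\le\frac12$, and $\sigma^2\le\rho\ell^2$. Since $\phi''(y)=2\sigma^2(y^2+4\sigma^2)^{-3/2}$, it follows that
\begin{equation}\label{taylor}
\phi(x-\xi)\le\phi(x)+\rho\xi+8\rho\xi^2/\ell\qquad\text{for }|\xi|\le\ell/2.
\end{equation}

\smallskip

{\it Step 1: the degeneration.} We have $\epsilon\ell\ge4m$. By Bertrand's postulate there is a prime $p>m$ such that $M=(p+1)/2$ satisfies
$$\epsilon\ell/3\le M\le\epsilon\ell.$$
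We have $Nx\le g-1$, and Clifford's theorem with \eqref{many} gives $N\phi(x)\le g+1$. So $N\ell=Nx+2N\phi(x)\le4g$. It follows that $2NM\le g/4$ and $g\ge4N$. We can therefore satisfy \eqref{genus} with genera $g(Y_v)$ which differ by at most $1$, and then $2\le g(Y_v)\le g/N$. Take the $Y_v$ very general.

Form the family of section 4. Its geometric generic fibre has a semistable bundle of reduced slope $-Nx$ satisfying \eqref{many}, and one of its stable factors has the same properties. From now on $E$ denotes this factor, of rank $n$ and with $h^0(E)=k$. Put
$$u=NMn\rho,\qquad\eta=\alpha^2u.$$
Note that $Nn\phi(x)=u\ell/M\le3u/\epsilon$. Choose $e$ with $(NMn+k)/e\le\eta$, and choose $\Lambda$ by Lemma \ref{lattice}. Write $\nu=\nu(\FF)$.

A semistable bundle on $Y_v$ of reduced slope $-y$ has at most $\phi(y)$ sections per unit of rank. Suppose that all $|a_v|\le3$, and apply this to the Harder-Narasimhan factors of $G^a$. Lemma \ref{lattice}(i), \eqref{taylor} and Lemma \ref{count} give $h^0(G^a)\le2Nn\phi(x)$, and more precisely
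\begin{equation}\label{Ybound}
h^0(G^a)\le Nn\phi(x)-\rho\chi(F^a)+1568\,\epsilon u\le k-\rho\chi(F^a)+\eta .
\end{equation}
The last inequality uses \eqref{many}.

By Lemma \ref{lattice}(ii), all subbundles of $F^0$ have $\chi\le0$. So all subbundles of $F^3$ have slope at most $4NM$, and $\nu\le h^0(F^3)\le5NMn$. By Lemma \ref{count}, \eqref{Ybound} and Lemma \ref{lattice}(iii),
$$\nu\ge2u+\rho\overline\chi(\FF)-\eta\ge2u-\alpha\rho\nu-2\eta.$$
Hence
\begin{equation}\label{nu}
\rho\nu\le5u,\qquad\nu\ge u .
\end{equation}

\smallskip

{\it Step 2: the span of the sections over $B$.} Let $\mathcal T\subset f_*F^5$ be the $\cO_B$-submodule generated by $V\cap H^0(F^5)$, and let $T^*\subset\FF$ be its generic fibre. As $\mathcal T$ is generated, $\chi(\mathcal T)\ge-m\rk T^*$. Heights are non-negative, so all subsheaves of $f_*F^0$ have $\chi\le0$. Since $f_*F^{-2}=(f_*F^0)(-2P)$, this gives
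$$\chi(\mathcal T\cap f_*F^{-2})\le-2m\rk T^*.$$
So the image of $\mathcal T$ in $f_*(F^5/F^{-2})$ has length at least $m\rk T^*$. Its projection to the summand belonging to $D_v$ is generated by at most $c_v(-2)$ elements, each killed by the seventh power of a local parameter. Therefore $m\rk T^*\le7h^0(G^{-2})\le42u/\epsilon$, that is,
\begin{equation}\label{small}
\kappa m\rk T^*\le\eta .
\end{equation}
Thus Lemma \ref{base} applies, with error at most $\eta$, to every bundle on $B$ of rank at most $\rk T^*$.

\smallskip

{\it Step 3: the choice of $b$.} The subspaces $A_\theta(T^*)\subset\FF$ depend only on generic fibres, and so not on $b$. Put
$$R_\theta=\max_{A\subset A_\theta(T^*)}\delta^b(A)\ge0,\qquad R=\int_0^1R_\theta\,d\theta,\qquad\overline c=\frac12\sum_v\big(c_v(b_v)+c_v(b_v-1)\big).$$
By Lemma \ref{random}, \eqref{ranks} and \eqref{small}, we have $\EE R\le\sqrt m\rk T^*\le\eta$. By Lemma \ref{count}, \eqref{Ybound}, \eqref{mean} and Lemma \ref{lattice}(iii),
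$$\EE\,\overline c\le k-\rho\overline\chi(\FF)+\eta\le k+\alpha\rho\nu+2\eta.$$
So we can fix $b$ with
\begin{equation}\label{choice}
\overline c+2R\le k+\alpha\rho\nu+4\eta .
\end{equation}
Put $F=F^b$ and $W=f_*F$, and regard $T^*$ as a subbundle of $W$. By Lemma \ref{mono}, \eqref{ranks} and the non-negativity of heights,
\begin{equation}\label{subs}
\chi(T')\le\tfrac12m\rk T'+R\qquad\text{for all subbundles }T'\subset T^*.
\end{equation}

\smallskip

{\it Step 4: a subbundle of small height with nearly split fibres.} Let $U_v$ be the image of $V_v(b_v)$ in $F|_{D_v}$. The kernel of this evaluation is $V_v(b_v-1)$. For $z\in P$, let $U_z\subset W_z$ be the sum of the two spaces $U_v$ lying over $z$. It is split, and
$$w:=\sum_z\dim U_z=\sum_v\big(c_v(b_v-1)-c_v(b_v)\big).$$
Let $I$ be the dimension of the cokernel of
$$\varphi:V\to\bigoplus_vV/V_v(b_v).$$
Its kernel $V\cap H^0(W)$ has dimension $k-\overline c+w/2+I$. The kernel consists of sections of $T^*$ whose value at each $z\in P$ lies in $U_z$. Apply Lemma \ref{base} to the subsheaf of $T^*$ defined by these conditions. We obtain a subbundle $T\subset T^*$ with
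$$k-\overline c+\frac w2+I\le\chi(T)-\sum_z\dim T_z/(T_z\cap U_z)+\eta .$$
Put $r=m\rk T$ and $J=\sum_z\dist(T_z,U_z)$. The sum in the last display equals $(J+r-w)/2$.

Write $A_\theta=A_\theta(T)$, and put
$$\gamma_\theta=R_\theta+\tfrac12NM\rk A_\theta-\chi(A_\theta),\qquad\Gamma=\int_0^1\gamma_\theta\,d\theta .$$
By Lemma \ref{mono} and the definitions of $R_\theta$ and of the height,
\begin{equation}\label{gamma}
\gamma_\theta\ge\alpha\nu(A_\theta)\ge0,\qquad\chi(T)=\tfrac12r+R-\Gamma-\hgt T .
\end{equation}
Substituting, and using \eqref{choice}, we arrive at the basic inequality
\begin{equation}\label{basic}
\Gamma+\hgt T+I+\tfrac12J+R\le\alpha\rho\nu+5\eta .
\end{equation}
Every term on the left is non-negative. By \eqref{nu}, each is therefore $O(\alpha u)$. Here and below, implied constants depend only on $C_1$.

\smallskip

{\it Step 5: most sections lie in $T$.} Let $V'=V\cap H^0(W(3P))$. This space lies in $T^*$, and contains $V^a$ for all real $a\le3$. We claim that
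\begin{equation}\label{inT}
\dim V'/(V'\cap T)=O(\alpha u).
\end{equation}
Divide $P$ into nine sets $P_i$, each with at most $m/8$ points. Put $V'_i=V\cap H^0(W(3P_i))$. Let $Q_i$ be the sum of the spaces $V_v(b_v+3)/V_v(b_v)$ with $D_v$ lying over $P_i$. Then $V_i'=\varphi^{-1}(Q_i)$ and $V'=\varphi^{-1}(\bigoplus Q_i)$. The image of $\varphi$ meets each $Q_i$ in codimension at most $I$. So $\sum V'_i$ has codimension at most $9I$ in $V'$, and it suffices to prove \eqref{inT} for each $V'_i$.

At a point $z\in P-P_i$, the elements of $V'_i$ take values in $U_z$. Those which take values in $T_z$ at all such points form a subspace of codimension at most $J$. Modulo $T$, they are sections of $(T^*/T)\otimes L$, where $L=\cO_B(4P_i-P)$ has degree at most $-m/2$. By \eqref{subs} and \eqref{gamma}, every subbundle $(T'/T)\otimes L$ has Euler characteristic at most
$$\chi(T')-\chi(T)-\tfrac12m(\rk T'-\rk T)\le\Gamma+\hgt T .$$
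Lemma \ref{base} now gives $h^0((T^*/T)\otimes L)\le\Gamma+\hgt T+\eta$. This proves \eqref{inT}.

\smallskip

{\it Step 6: most sections lie in $A_\theta$.} Put $r_\theta=m\rk T_\theta$. By Lemma \ref{base} and \eqref{subs},
$$h^0(T(3P))\le\tfrac72r+R+\eta .$$
We have $\chi(A_\theta)\ge\frac12NM\rk A_\theta-\gamma_\theta$. So \eqref{gap1} and \eqref{ranks} give
$$h^0(T_\theta(3P))\ge\chi(T_\theta)+3r_\theta\ge\tfrac72r_\theta-\gamma_\theta-\Gamma-\hgt T .$$
Combining these with \eqref{inT}, we find
$$\dim V'/(V'\cap A_\theta)\le\tfrac72(r-r_\theta)+\gamma_\theta+O(\alpha u).$$
The spaces $U_z$ are split, so $\sum\dfc T_z\le J$ by \eqref{lip}. Hence \eqref{gap2} shows that $\int_0^1(r-r_\theta)\,d\theta=O(\alpha u)$. Since $\nu-\nu(A_\theta)\le\dim V'/(V'\cap A_\theta)$, it follows that
$$\int_0^1\nu(A_\theta)\,d\theta\ge\nu-O(\alpha u).$$

By \eqref{gamma}, this gives $\Gamma\ge\alpha\nu-O(\alpha^2u)$. But $\rho\le\frac12$, so \eqref{basic} gives $\Gamma\le\frac12\alpha\nu+5\alpha^2u$. Therefore $\nu=O(\alpha u)$. If $\alpha$ is small enough in terms of $C_1$, this contradicts $\nu\ge u>0$.
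\end{proof}

\begin{thm}[Assertion (A)]\label{main}
There are absolute constants $C$ and $\beta>0$ such that, for every $g\ge2$, every semistable bundle $E$ of rank $n$ on a very general curve of genus $g$ satisfies
$$h^0(E)h^1(E)\le C^2n^2g^{2-2\beta}.$$
In particular, if $k\ge1$ and $k(k-d+n(g-1))>C^2n^2g^{2-2\beta}$, then $\bn$ is empty for all curves in a dense Zariski open subset of $\mathcal M_g$.
\end{thm}

\begin{proof}
Define $\beta$ by $N^{-\beta}=1-\epsilon_0$. Starting from $\sigma(1)=0$, Proposition \ref{step} gives $\sigma(N^j)\le\sigma_0N^{j(1-\beta)}$ for all $j\ge0$. Taking $N^{j-1}<g\le N^j$, we get $\sigma(g)\le N\sigma_0\,g^{1-\beta}$.
\end{proof}

\begin{cor}[Assertion (B)]\label{corB}
Every bundle $E$ of rank $n$ on a very general curve of genus $g$ satisfies
$$0\le h^0(E)-\max_{E'\subset E}\chi(E')\le Cng^{1-\beta}.$$
\end{cor}

\begin{proof}
The first inequality is clear. For each Harder-Narasimhan factor $E_i$, the theorem gives
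$$h^0(E_i)-\chi(E_i)_+=\min\{h^0(E_i),h^1(E_i)\}\le Cg^{1-\beta}\rk E_i.$$
Sum over $i$ and use \eqref{HN}.
\end{proof}

\section{Comparison with the known regions of the BN map}

We end by translating Theorem \ref{main} to the $(\mu,\lambda)$-plane. The upper boundary of the BN map is the {\it Brill-Noether function} $\Phi_X$ of \cite{FN}: the value $\Phi_X(\mu)$ is the upper limit of $h^0/\rk$ over semistable bundles with slope tending to $\mu$.

\begin{cor}\label{map}
If $X$ is very general, then for all $\mu$
$$\Phi_X(\mu)\le\frac{\mu-g+1+\sqrt{(\mu-g+1)^2+4C^2g^{2-2\beta}}}2 .$$
The region between the graphs of $(\mu-g+1)_+$ and $\Phi_X$ has area $O(g^{2-2\beta}\log g)$.
\end{cor}

\begin{proof}
The inequality is (A), solved for $\lambda$. Its right side exceeds $(\mu-g+1)_+$ by at most $\min\{Cg^{1-\beta},\,C^2g^{2-2\beta}/|\mu-g+1|\}$. Integrate over $0\le\mu\le2g-2$.
\end{proof}

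The BN curve is given by the same formula, with $g-1$ in place of $C^2g^{2-2\beta}$. The region $BMNO$ reaches to within $1$ of the BN curve \cite[Proposition 4.11]{BMNO}. So, up to this error, the true boundary lies between two hyperbolas with the same asymptotes. The following table compares the bounds for large $g$. The last column is the area between the bound and the graph of $(\mu-g+1)_+$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c}
 & value at $\mu=g-1$ & area\\ \hline
Clifford's theorem & $\sim g/2$ & $\sim g^2/2$\\
Feyzbakhsh-Li \eqref{FL} & $\sim g/4$ & $\sim g^2/6$\\
Corollary \ref{map} & $O(g^{1-\beta})$ & $O(g^{2-2\beta}\log g)$\\
Existence \cite{Te1,BMNO} & $\sim\sqrt g$ & $\sim g\log g$
\end{tabular}
\end{center}

For $\mu\le g-1$, Corollary \ref{map} improves on \eqref{FL} once $\mu$ exceeds a constant multiple of $g^{1-\beta}$. For much smaller slopes, and in small genus, the earlier bounds are better.

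\begin{rem}
Assertion (A) is false for Petri curves in general. A curve of genus $g\ge4$ generating the Picard group of a K3 surface carries a semistable bundle of rank $2$ and slope $g-1$ with $\lfloor g/2\rfloor+2$ sections \cite{FL}, and the general such curve is a Petri curve \cite{Laz}. In particular, (A) cannot be proved by specialising to these curves.
\end{rem}

\begin{rem}
Two questions remain open. The first is whether (A) holds for every $\beta<\frac12$. Our induction gains only a small fixed factor at each step, and gives no information on this. The second is whether (A) holds, for all ranks at once, on a Zariski open subset of $\mathcal M_g$. The open set in Theorem \ref{main} may depend on $(n,d,k)$.
\end{rem}

\end{document}
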